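# Hitting Clique Subdivisions in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Topological Minor Deletion we are given an $n$-vertex graph $G$, an integer $k$, and a family $\mathcal F$ of graphs with at most $h$ vertices each. We must delete at most $k$ vertices so that no member of $\mathcal F$ remains as a topological minor. Fomin, Lokshtanov, Panolan, Saurabh and Zehavi proved that this problem is fixed-parameter tractable, with an unspecified dependence on $k$ and $h$. They asked which families allow single-exponential time. We give a randomized $2^{O(k)}n^{O(1)}$-time algorithm when $\mathcal F$ consists of any fixed clique, and when $\mathcal F$ is any fixed family with a subcubic member. We also prove that, unless FPT = W[1], an algorithm for general families needs time double exponential in $h$, whatever its dependence on $k$.

## 1 Introduction

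For a graph property $\Pi$, the $\Pi$-Deletion problem asks for at most $k$ vertices whose removal leaves a graph in $\Pi$. The Graph Minors project shows that this problem is fixed-parameter tractable (FPT) whenever $\Pi$ is minor-closed. Fomin et al. [1] extended this to every property defined by finitely many forbidden *topological* minors, that is, by excluding subdivisions.

> **Topological Minor Deletion (TM-Deletion)**
> **Input:** A graph $G$, an integer $k$, and a family $\mathcal F$ of graphs with at most $h$ vertices each.
> **Question:** Is there a set $S$ of at most $k$ vertices such that $G-S$ contains no subdivision of a member of $\mathcal F$?

Their algorithm takes time $f(k,h)n^4$ for a computable but enormous $f$. They close by asking whether restrictions on $\mathcal F$ permit a single-exponential bound. This suggests a two-part question.

> *Can the basic topological obstructions be hit in time $2^{O(k)}n^{O(1)}$? How large must the dependence on their size be?*

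The most basic obstructions are the cliques, since every proper class closed under topological minors excludes one. We settle the first part for them.

**Theorem 1.** *TM-Deletion has a randomized $2^{O(k)}n^{O(1)}$-time algorithm for*

1. *$\mathcal F=\{K_r\}$, for every fixed $r$, and*
2. *every fixed finite $\mathcal F$ that contains a graph of maximum degree at most three.*

*The algorithm outputs only valid solutions. If a solution exists, it finds one with probability at least $1/2$.*

For the second part of the question we prove a lower bound.

**Theorem 2.** *There is a constant $c>0$ such that, unless FPT = W[1], TM-Deletion cannot be solved in time $f(k)\cdot 2^{2^{ch^2}}N^{O(1)}$ for any computable $f$, where $N$ is the input size. This holds even if all members of $\mathcal F$ are connected. With $ch$ in place of $ch^2$, it holds even on planar graphs of treewidth at most three.*

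**Remarks to Theorems 1 and 2.** For $r\ge5$, the graphs without a $K_r$-subdivision include all cubic graphs, and so they contain every graph as a minor. The first case of Theorem 1 is therefore beyond results on minor-closed classes. The second case includes all proper minor-closed classes. Theorem 2 rules out any running time $2^{\mathrm{poly}(k,h)}N^{O(1)}$.

We do not obtain single-exponential time for *every* finite family; Section 10 explains the obstacle. We also do not claim that $2^{O(k)}$ is optimal. The usual matching lower bound rests on the Exponential Time Hypothesis, which was recently refuted (see [2]) and is not used here.

### 1.1 Related Work

The case $k=0$ was shown to be FPT by Grohe, Kawarabayashi, Marx and Wollan [3]. Golovach, Stamoulis and Thilikos [4] treated TM-Deletion on planar inputs. We know of no published $2^{\mathrm{poly}(k)}$ bound for general inputs, even for $\mathcal F=\{K_5\}$.

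More is known for minors. Single-exponential algorithms exist when a planar graph is forbidden [5, 6]. Planarization takes time $2^{O(k\log k)}n$ [7], and every minor-closed class can be handled in time $2^{\mathrm{poly}(k)}n^{O(1)}$ [8, 9, 10]. Cavallaro et al. [11] test for a minor in time double exponential in a polynomial of its size. Lower bounds for hitting minors are studied in [12].

### 1.2 Our Methods

Like [1], we separate three situations: small treewidth, a large flat wall, and a large clique minor. The difference is that we can spend only a constant number of random bits per deleted vertex.

Several tools are borrowed:

- marking in tree decompositions, from Kim et al. [6], and protrusion replacement [5, 13];
- marking representative solutions inside an annulus, from [4];
- linear-size representatives, which Baste, Sau and Thilikos [14] obtained for minors;
- important separators [15, 16], which [1] also uses for clique minors.

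Our count of dynamic programming states is in the spirit of the Catalan structures of Dorn, Fomin and Thilikos [17].

**Organization of the paper.** Section 2 gives an overview and Section 3 collects known results. Section 4 reduces Theorem 1 to two technical theorems, which are proved in Sections 5–8. Section 9 proves Theorem 2.

## 2 Overview of the Proof and Techniques

Iterative compression gives a solution $X$ that is one vertex too large. Suppose first that $G-X$ excludes a fixed minor.

**Small treewidth.** A separator of size $m$ can carry $2^{\Omega(m\log m)}$ different behaviors. We show that only $2^{O(m)}$ of them arise by deleting $m$ vertices from one fixed graph. Each partial solution has a sketch of linear size. We draw all sketches over one fixed system of paths, which lets us recover their boundary labels from $O(m)$ bits.

**A large flat wall.** If a large part of the wall has few neighbors in $X$, we find an irrelevant edge without guessing. Otherwise we guess a ring of the wall that the solution avoids and cut the graph along it. The second case occurs only $O(k)$ times.

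**A large clique minor.** In general $G-X$ also has bounded-degree parts with large clique minors. After a solution is deleted, we split these parts into highly connected pieces. A piece that still has a large clique minor contains few vertices that can be branch vertices of $K_r$. This lets us push its boundary to a minimum cut. We guess the cut at a cost linear in its size and make everything behind it undeletable.

## 3 Preliminaries

Graphs are finite and simple. For a vertex set $P$, $N(P)$ is the set of vertices outside $P$ with a neighbor in $P$. A *model* of $H$ is a subgraph that is a subdivision of $H$.

Until Section 9 the family $\mathcal F$ is fixed and $h\ge4$. A graph is *$\mathcal F$-free* if it has no model of a member of $\mathcal F$; it then has no model of $K_h$. A *solution* is a set $S$ of at most $k$ vertices such that $G-S$ is $\mathcal F$-free. Constants may depend on $\mathcal F$ and on the order $t$ of an excluded clique minor.

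### 3.1 Equivalence and folios

Let $G$ and $G'$ share a set $B$ of boundary vertices. We write $(G,B)\equiv(G',B)$ if the following holds for every graph $K$ that meets them only in $B$, and every $B'\subseteq B$: the graph $(G\cup K)-B'$ is $\mathcal F$-free exactly when $(G'\cup K)-B'$ is.

The *folio* of $(G,B)$ consists of the graphs on $B$ and at most $h$ further vertices that have a model in $G$ in which each vertex of $B$ represents itself. Equal folios imply equivalence. For bounded $|B|$ there are boundedly many folios. A folio, with a model of each of its members, can then be computed in polynomial time [3].

### 3.2 Sparsity and marking

**Lemma 3.1.** *There is $\alpha=\alpha(h)$ with the following property. Let $G$ have no model of $K_h$, let $Z\subseteq V(G)$, and let $R_1,\dots,R_s$ be disjoint connected sets outside $Z$. Then*

*(a) $\sum_i|N(R_i)\cap Z|\le\alpha(|Z|+s)$, and*

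*(b) there are at most $\alpha(|Z|+1)$ distinct sets $N(R_i)\cap Z$.*

*Proof.* (a) Contract each $R_i$ and keep only the edges to $Z$. If this bipartite graph has large average degree, it has an $h^2$-linked subgraph of large minimum degree [18]. It then has a model of $K_h$ with all branch vertices in $Z$. Contracted vertices have degree two in this model, so it expands to a model in $G$.

(b) Build a graph on $Z$ by letting each $R_i$ in turn add one missing edge inside $N(R_i)\cap Z$, if possible. The result is a topological minor of $G$, so it has bounded degeneracy, and hence $O(|Z|+1)$ edges and cliques. Every $R_i$ either added an edge or has a clique as its neighborhood. ∎

Discarding the sets that meet a solution gives the following.

**Corollary 3.2.** *Suppose some solution avoids $Z$, and let $L\ge2\alpha$. A family of disjoint connected sets outside $Z$, each with at least $L$ neighbors in $Z$, has at most $k+2\alpha|Z|/L$ members.*

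**Lemma 3.3** (after [6])**.** *Let a rooted tree decomposition of $G-Z$ be given. Suppose at most $\nu$ disjoint connected sets outside $Z$ can each have $L$ or more neighbors in $Z$. In polynomial time we can mark at most $2\nu$ nodes with the following property. Each component left after deleting $Z$ and the marked bags has fewer than $L$ neighbors in $Z$, and its other neighbors lie in at most two adhesion sets of marked nodes.*

*Proof.* Repeatedly mark a lowest node whose subtree, minus the bags already marked, contains a connected set with $L$ neighbors in $Z$. These connected sets are disjoint. Then close the marked set under lowest common ancestors. ∎

**Proposition 3.4.** *The following results are known.*

*(a) [19] In polynomial time, a $K_t$-minor-free graph can be partitioned into paths and given a tree decomposition in which each bag is a union of at most $t^2$ of the paths.*

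*(b) [20] There are $2^{O(m)}$ unlabeled $K_t$-minor-free graphs on $m$ vertices.*

*(c) [21] There is $c=c(h)$ such that a graph with no model of $K_h$ has a tree decomposition of adhesion at most $c$ in which each torso is $K_c$-minor-free or has at most $c$ vertices of degree above $c$. It can be found in polynomial time.*

*(d) [22, (5.4)] Let $T$ be a vertex set, and fix a clique minor with at least $3|T|/2$ branch sets. Suppose no separation $(P,P')$ of order less than $|T|$ has $T\subseteq P$ and a branch set disjoint from $P$. Then any disjoint pairs in $T$ can be joined by disjoint paths whose interiors avoid $T$.*

*(e) [15, 16] Fix a set of target vertices. Call a connected target-free set* important *if each of its connected target-free proper supersets has more neighbors. At most $4^b$ important sets contain a given vertex and have at most $b$ neighbors. They can be listed in time $4^bn^{O(1)}$.*

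In (a), the parts given by [19] are spanned by trees with fewer than $t$ leaves, which we split into paths.

### 3.3 Flat walls

We use flat walls as in [23, 24]. The *compass* of a wall consists of its perimeter and the component, after deleting the perimeter, that contains its interior. Only perimeter vertices have neighbors outside the compass. A flat wall of height $w$ has $\Omega((w/w')^2)$ flat subwalls of height $w'$ with disjoint compasses. This requires an adjustment of perimeters [24] that plays no role below.

The *layers* of a wall are its concentric cycles. A *ring of width $\kappa$* is the part of the compass between two layers at distance $\kappa$, where the inner layer bounds a subwall of height at least $\kappa$. A ring includes its two *bounding cycles*. It is connected, and only these cycles have neighbors outside it.

**Proposition 3.5.** *For every $t$ there is $a$ such that, given a $K_t$-minor-free graph $J$ and an integer $w$, we can find one of the following in polynomial time:*

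- *a tree decomposition of $J$ of width $O(w)$;*
- *a set $A$ with $|A|\le a$, a flat wall of height $w$ in $J-A$, and a tree decomposition of its compass of width $O(w)$.*

*Proof.* The algorithm of [25] returns a decomposition of width $O(w)$ or a wall whose height is any prescribed multiple of $w$. The flat wall theorem [23, 24] turns such a wall into a set $A$ and a flat subwall. Let $C$ be its perimeter and $K^\circ$ the rest of its compass. Run [25] on $K^\circ$. If it returns a decomposition, discard the outer layer and stop.

Otherwise apply the flat wall theorem in $J$ to the new wall, obtaining a set $A'$. Take $2a+2$ subwalls with disjoint compasses. The set $(A\cup V(C))\setminus A'$ is a union of at most $2a+1$ connected sets disjoint from the new wall. Each of them meets at most one of the compasses. So some compass avoids $A\cup V(C)$ and lies in $K^\circ$. Repeat with this smaller compass. ∎

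A *linkage* is a set of disjoint paths. To *reroute* it is to replace it by one with the same pairs of ends.

**Proposition 3.6.** *For every $p$ there is $\kappa$ such that the following hold for linkages of at most $p$ paths.*

*(a) (Irrelevant vertex [22, 26].) If the compass of a flat wall of height $\kappa$ contains no end of the linkage, then the linkage can be rerouted to avoid a fixed central vertex of degree three in the wall.*

*(b) (Combing [27].) For a ring $Q$ of width $\kappa$, we can compute in polynomial time $E\subseteq E(Q)$ and $Y\subseteq V(Q)$ such that $|Y|\le\kappa$ and $Y$ separates the bounding cycles in $Q-E$. Moreover, consider any graph that contains $Q$ and attaches to it only at the bounding cycles. Every linkage in it with ends outside $Q$ can be rerouted to avoid $E$, using nothing new outside $Q$.*

The theorem of [27] concerns a plane annulus crossed by disjoint paths, called rails. It confines the linkage to boundedly many rails around the middle layers. Thus $E$ consists of the other edges there, and $Y$ has one vertex on each rail. Both parts pass from plane subgraphs to flat walls in the usual way [1, 24]. A flap containing no end carries at most one path, so it can be replaced by a clique on its at most three attachments.

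## 4 Statements of Main Theorems

The first theorem holds for every finite family.

**Theorem 3.** *Fix $\mathcal F$ and $t$. Let the input be a graph $G$, an integer $k$, a set $D$ of undeletable vertices, a set $X$ of size $O(k)$, and a union $U\subseteq D$ of components of $G-X$. Suppose $G-X-U$ is $K_t$-minor-free. If some solution avoids $D$, then a randomized $2^{O(k)}n^{O(1)}$-time algorithm finds one with probability $2^{-O(k)}$.*

**Theorem 4.** *Let $\mathcal F=\{K_r\}$ with $r\ge5$. There are a constant $t$ and a randomized $2^{O(k)}n^{O(1)}$-time algorithm with the following behavior. Given $G$, $k$ and a set $X$ such that $|X|\le k+1$ and $G-X$ is $\mathcal F$-free, it outputs an instance as in Theorem 3. Every solution of the output can be converted in polynomial time to a solution of $G$. If $G$ has a solution, then with probability $2^{-O(k)}$ the output has one that avoids $D$.*

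*Proof of Theorem 1.* Add the vertices of $G$ one at a time. The previous solution and the new vertex form a set $X$ of size at most $k+1$ whose removal leaves an $\mathcal F$-free graph.

If $\mathcal F$ has a subcubic member, then $\mathcal F$-free graphs are $K_h$-minor-free, because a subcubic minor is also a topological minor. So Theorem 3 applies with $D=U=\emptyset$. This covers $K_r$ for $r\le4$. For $r\ge5$, apply Theorem 4 and then Theorem 3. Repeat each step $2^{O(k)}\log n$ times and check the outputs using [3]. ∎

The second case of Theorem 1 uses only Theorem 3, so we may use it when proving Theorem 4.

## 5 Cutting a Flat Wall along a Ring

Let a wall be flat in $G-X$, and let $Q$ be a ring or a compass in it. Write $Q^+$ for $Q$ together with its edges to $X$. The boundary of $Q^+$ consists of the neighbors in $X$ and the bounding cycle or cycles.

**Lemma 5.1.** *For every $a$ there is $\kappa$ with the following property. Given a ring $Q$ of width $\kappa$ with at most $a$ neighbors in $X$, we can compute in polynomial time $E\subseteq E(Q)$ and $Y\subseteq V(Q)$ such that $|Y|\le\kappa$, the set $Y$ separates the bounding cycles in $Q-E$, and $Q^+\equiv Q^+-E$.*

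*Proof.* Let $A$ be the set of neighbors in $X$. Call a vertex of a model *special* if it is a branch vertex, lies in $A$, or is adjacent in the model to such a vertex. Deleting $A$ and the branch vertices leaves a linkage with special ends. A model of a member of $\mathcal F$ has fewer than $g=g(a,h)$ special vertices.

Inside $Q$, take $g$ disjoint outer rings $Q_i$ and $g$ disjoint inner rings $Q'_j$, with a wide middle zone between the two groups. Proposition 3.6(b) gives sets $E_i,Y_i$ and $E'_j,Y'_j$. Let $M_{ij}$ be the component of $Q-E_i-E'_j-Y_i-Y'_j$ that contains the middle zone, together with its incident edges in $Q^+-E_i-E'_j$. Its boundary lies in $Y_i\cup Y'_j\cup A$ and so has bounded size.

Fix a model of each member of the folio of each $M_{ij}$. These models have boundedly many special vertices in total. Hence a wide enough middle zone contains a ring that avoids them all and is wide enough to comb each of these models. Let $E,Y$ be the sets of that ring. Deleting $E$ preserves the folio of every $M_{ij}$.

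Now take a model of a member of $\mathcal F$ in any graph glued to $Q^+$. Some $Q_i$ and some $Q'_j$ contain none of its special vertices. Comb it in both, so that it avoids $E_i\cup E'_j$. Then replace its part in $M_{ij}$ by one that avoids $E$. ∎

**Lemma 5.2.** *For every $a$ there is $w$ with the following property. Given a flat wall of height $w$ whose compass $K$ has at most $a$ neighbors in $X$, we can find in polynomial time a vertex $v$ of degree three in the wall such that $K^+\equiv K^+-e$ for every edge $e$ at $v$.*

*Proof.* Apply Lemma 5.1 to an outer ring. Let $M$ be the component of $K-E-Y$ containing the center, with its incident edges in $K^+-E$. Fix a model of each member of its folio. For large $w$, some subwall inside the ring has a compass that contains no special vertex of these models. By Proposition 3.6(a), each model can be rerouted to avoid a central vertex $v$ of that subwall. Thus $K^+\equiv K^+-E\equiv K^+-E-v$. Every graph between the first and the last is equivalent to both. ∎

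## 6 Graphs with Small Treewidth

### 6.1 Representatives of linear size

**Lemma 6.1.** *Let $G$ be $\mathcal F$-free, let $X\subseteq B\subseteq V(G)$, and let $G-X$ be $K_t$-minor-free. Let $F$ be a subgraph of maximum degree at most two. In polynomial time we can find a spanning subgraph $G'\supseteq F$ with $(G',B)\equiv(G,B)$, and a set $Z\supseteq B$ of size $O(|B|)$, such that each component of $G'-Z$ has $O(1)$ neighbors.*

*Proof.* Start with $G'=G$, $Z=B$ and $b=|B|$. We maintain that each component of $G'-Z$ has at most $b$ neighbors, and we halve $b$ until it is below a constant.

Apply Proposition 3.5 to each component $R$, with $w$ a large multiple of $\sqrt b$. Suppose it returns a wall. This wall has $b$ subwalls with disjoint compasses, each large enough for Lemma 5.2 with $a+2\alpha$ neighbors. By Lemma 3.1(a), one of the compasses has at most $2\alpha$ neighbors in $N(R)$. Lemma 5.2 gives a vertex with three incident edges, and one of them is not in $F$. Delete that edge and restart.

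Otherwise $G'-Z$ has a tree decomposition of width $O(\sqrt b)$. Apply Lemma 3.3 with $L=b/4$, where Lemma 3.1(a) gives $\nu=O(|Z|/b)$. Add the marked bags to $Z$. Each component now has at most $b/4+O(\sqrt b)\le b/2$ neighbors, and $|Z|$ has grown by a factor $1+O(b^{-1/2})$. The product of these factors is bounded. ∎

### 6.2 Counting partial solutions

**Lemma 6.2.** *Let $X\subseteq B\subseteq V(G)$, $|B|\le m$, and let $G-X$ be $K_t$-minor-free. Let $\mathcal S$ be a family of sets of size at most $m$, each disjoint from $B$ and leaving an $\mathcal F$-free graph when deleted. In time $2^{O(m)}(n|\mathcal S|)^{O(1)}$ we can partition $\mathcal S$ into $2^{O(m)}$ classes such that $(G-S,B)\equiv(G-S',B)$ within each class.*

*Proof.* We may assume $\mathcal S\ne\emptyset$.

**The skeleton.** Apply Proposition 3.4(a) to $G-X$, and then Lemma 3.3 with $Z=X$ and $L=2\alpha$. Also mark a node for each vertex of $B\setminus X$, and close under lowest common ancestors again. By Corollary 3.2, $O(m)$ nodes are marked.

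The *members* are the paths in marked bags and the single vertices of $X$. Let $F$ be the union of the member paths. A *cell* is a component of what remains after deleting all members. An edge outside $F$ that joins two vertices of members is regarded as subdivided, and its subdividing vertex is also a cell. Each cell is adjacent to at most $c=O(1)$ members. None of this depends on $S$.

**Sketches.** For $S\in\mathcal S$, apply Lemma 6.1 to $G-S$ and $F-S$. As the boundary use $B$ together with the ends of the paths of $F-S$. This gives $G'$ and $Z$ with $|Z|=O(m)$.

The *sketch* of $S$ records $G'[Z]$. For each set $N$ that is the neighborhood of a component of $G'-Z$, it also records the folio of the union of all such components, with boundary $N$. By Lemma 3.1(b), the sketch has size $O(m)$.

Put two sets in the same class if their sketches are isomorphic by a map fixing $B$. This implies equivalence, and it can be tested in time $2^{O(m)}$ [28]. It remains to count the classes.

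For each $N$, choose one component $R$ with neighborhood $N$. It contains at most $2|N|$ subpaths of $F$. Extend them to a minimal tree in $R$ adjacent to all of $N$, and add one edge from the tree to each vertex of $N$. Let $G''$ be the union of these graphs with $F-S$ and $G'[Z]$.

The *nodes* of $G''$ are the vertices of $Z$, the vertices of degree other than two, and one chosen vertex in each tree. Suppressing all other vertices leaves a multigraph with $O(m)$ nodes and edges. The sketch is determined by this multigraph and $O(1)$ further bits per node and edge. So it suffices to describe the multigraph, including the labels of $B$, with $O(m)$ bits.

**Intervals.** For a subpath $I$ of a member path, let $\mu(I)$ be the set of members adjacent to a cell adjacent to $I$. We claim that, for a large constant $L$, any family of $s$ disjoint subpaths with $|\mu(I)|>L$ has $s=O(m)$.

The bipartite graph of these subpaths and the cells is $K_t$-minor-free. Orient it with out-degrees at most $d=O(1)$. For each $I$, choose $L'=L-cd$ members, other than its own path, that are adjacent to cells pointing to $I$. Each cell picks a random out-neighbor, if it has one. Let $R_I$ be $I$ together with the cells that picked it. Color the member paths red or blue at random.

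Count the pairs $(I,P)$ in which $I$ is red and $P$ is a chosen member that is adjacent to $R_I$ and is blue or in $X$. The expected count is at least $sL'/(4d)$. We bound it from above in two parts.

- For blue $P$, contract the blue paths in $G-X$ and apply Lemma 3.1(a). This gives $O(m+s)$ pairs.
- For $P\in X$, fix $S_0\in\mathcal S$. At most $m$ sets $R_I$ meet $S_0$, and they contribute at most $mL'$ pairs. Lemma 3.1(a) in $G-S_0$ bounds the rest by $O(m+s)$.

The hidden constants do not depend on $L$, so the claim follows.

Now cut each member path greedily into *intervals*, each of which is a single vertex or satisfies $|\mu(I)|\le L$. Make each vertex of $B\setminus X$ an interval of its own. By the claim there are $O(m)$ intervals. An interval is *long* if it has more than one vertex.

**Colors.** The description first records which single-vertex intervals belong to $S$, using $O(m)$ bits. Fix $S_0\in\mathcal S$ with the same record. The *atoms* are the other intervals and the vertices of $X$. The *trace* of a cell is its set of adjacent atoms.

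There are $O(m)$ traces. Indeed, Lemma 3.1(b), applied to $G-X$ with the intervals contracted, leaves $O(m)$ possibilities for the intervals in a trace. If one of them is long, the part in $X$ has at most $2^L$ possibilities. The remaining traces consist of single vertices outside $S_0$. At most $m$ cells meet $S_0$, and Lemma 3.1(b) in $G-S_0$ bounds the traces of the others.

The *color* of a cell is the set of members that contain an atom of its trace. There are $O(m)$ colors. Applying Lemma 3.1(a) to one cell of each trace shows that there are $O(m)$ incidences between colors and intervals that are atoms. A long interval is incident with at most $2^L$ colors.

**The description.** Every vertex at which $G''$ passes between a member and a cell is a node. For a color $\gamma$, let $e_\gamma$ count the nodes and suppressed edges of $G''$ in cells of that color. We record all numbers $e_\gamma$, using $O(m)$ bits.

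Let $G_\gamma$ consist of this part of $G''$ and the whole members in $\gamma$. It is $K_{t+c}$-minor-free. After suppressing unnecessary vertices of degree two it has $O(1+e_\gamma)$ vertices. We record it as an unlabeled graph, with marks identifying its nodes, its members and the directions of its member paths. By Proposition 3.4(b) this takes $O(1+e_\gamma)$ bits.

Finally we record:

- the number of nodes in each interval;
- which consecutive nodes of each member path are joined along that path in $G''$;
- the colors attached at each node of a long interval;
- for each incidence of a color with a single-vertex atom, whether $G''$ uses it.

This takes $O(m)$ bits. On each member path, the $i$th attachment of $G_\gamma$ is the $i$th node that lists $\gamma$. So the pieces can be glued together uniquely. Every vertex of $B$ is an interval or lies in $X$, so its label is recovered as well. ∎

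### 6.3 Dynamic programming

**Lemma 6.3.** *Let $|X|=O(k)$, let $D\subseteq V(G)$, and let $G-X$ be $K_t$-minor-free and given with a tree decomposition of width $O(k)$. In time $2^{O(k)}n^{O(1)}$ we can list solutions avoiding $D$ so that the following holds. For every solution $S$ avoiding $D$, some listed $S'$ satisfies*
$$|S'|\le|S|,\qquad S'\cap X=S\cap X,\qquad (G-S',X\setminus S)\equiv(G-S,X\setminus S).$$

*Proof.* Take a nice tree decomposition and add $X$ to every bag. For each node we compute such a list for the graph below it, with the bag in place of $X$.

At an introduce node, extend each set in the permitted ways. At a forget node, keep the sets. At a join node, take the unions of pairs that agree on the bag. Discard sets that are not solutions of the current graph. For each possible intersection with the bag, delete that intersection, apply Lemma 6.2, and keep a smallest set from each class.

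Every list has size $2^{O(k)}$. The procedure is correct because equivalence is preserved under gluing. ∎

## 7 Graphs with a Large Flat Wall: Proof of Theorem 3

For each deletable vertex in $X$, initially or when it joins $X$, we toss a coin. We either delete it and decrease the budget, or add it to $D$. Thus $X\subseteq D$ throughout. We continue to write $k$ for the original budget.

In this section solutions are required to avoid $D$. Every step will preserve the property that a current solution, together with the vertices already deleted, solves the input. Call a run *correct* while a current solution exists.

Let $a$ come from Proposition 3.5. Let $\kappa$ come from Lemma 5.1 for $a+2\alpha$ neighbors, and put $L=4\alpha(\kappa+a)$. A large constant $C$ is chosen last.

Apply Proposition 3.5 with $w=Ck$ to each component of $J=G-X-U$. If every call returns a decomposition, apply Lemma 6.3 to $G-U$ and test the listed sets in $G$. In a correct run, one of them is a solution.

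Otherwise we have a set $A$ and a flat wall in one component. Choose subwalls $W_1^+$ and $W_2$ of height about $w/3$ with disjoint compasses. Let $W_1$ be the central subwall of $W_1^+$ of height about $w/10$.

**Case 1: the compass of $W_1$ or of $W_2$ has fewer than $L$ neighbors in $X$.** In that wall, choose $k+1$ disjoint rings $Q_i$ around a subwall $W'$ of height at least $w/20$. Make each wide enough for Lemma 5.1 with $a+L$ neighbors, and obtain $E_i$ and $Y_i$.

Let $G_i$ be the component of $J-A-E_i-Y_i$ that contains $W'$, with its incident edges in $G-E_i$. Its boundary $B_i$ has bounded size, and $G_i-B_i$ has a decomposition of width $O(k)$. Apply Lemma 6.3 to $G_i$, with $Q_i$ also undeletable. For each intersection with $B_i$ and each resulting folio, keep a smallest listed set and *mark* its vertices. This marks $O(k^2)$ vertices, with a constant independent of $C$.

Any solution avoids some $Q_i$. Replacing its part in $G_i$ by the corresponding marked set gives a solution of $G-E_i$. The new set still avoids $Q_i$, so by Lemma 5.1 it is a solution of $G$. We may therefore add to $D$ all unmarked vertices in the compass of $W'$.

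For large $C$, some subwall of the height required by Lemma 5.2 now has an undeletable compass. Delete an edge supplied by that lemma, and repeat. This case keeps a correct run correct.

**Case 2: both compasses have at least $L$ neighbors in $X$.** We show below that $|X|=O(k)$ throughout, with a constant independent of $C$. Take $\Omega(Ck/\kappa)$ disjoint rings of width $\kappa$ in $W_1^+$ around $W_1$. By Corollary 3.2, in a correct run at least $2k$ of them have fewer than $2\alpha$ neighbors in $X$.

Choose one of these at random and add its vertices to $D$. Apply Lemma 5.1, delete $E$, add $Y\cup A$ to $X$, and repeat. A fixed solution avoids the ring with probability at least $1/2$. So the run stays correct with probability at least $2^{-1-a}$.

**Analysis.** After a step of Case 2, the two compasses lie in different components of $J$, and components only shrink. After $s$ such steps, these components form a laminar family with at least $s$ minimal members. The compasses in the minimal members are pairwise disjoint and avoid the current $X$. Each is connected in the input graph and has at least $L$ neighbors in $X$ there.

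Let $X_0$ be the initial set $X$. In a correct run, Corollary 3.2 applied to the input graph gives
$$s\le k+\frac{2\alpha\bigl(|X_0|+s(\kappa+a)\bigr)}{L}.$$
Hence $s\le2k+|X_0|$, and $|X|=O(k)$. We abandon a run that exceeds this bound or finds no suitable ring.

Case 1 deletes an edge, so it occurs polynomially often. The run is correct to the end with probability $2^{-O(k)}$. ∎

## 8 Graphs with a Large Clique Minor: Proof of Theorem 4

Throughout this section $\mathcal F=\{K_r\}$ and $G-X$ is $\mathcal F$-free. We assume that a solution exists.

### 8.1 Reduction to bounded degree

**Lemma 8.1.** *For all $c$ and $\Delta$ there is $q$ such that the following holds. Any $P\subseteq V(G)\setminus X$ with $|N(P)|\le c$ and $|P|>q$ can be replaced in polynomial time by a smaller set, attached within $N(P)$, so that:*

- *$G-X$ remains $\mathcal F$-free;*
- *every solution of either graph yields a solution of the other that contains its vertices outside the replaced set;*
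- *if all vertices of $P$ have degree at most $\Delta$, then so do the new vertices, and no vertex of degree at most $\Delta$ gains neighbors.*

*Proof.* The pattern $K_r$ is connected and $G[P]$ is $\mathcal F$-free. So a solution with more than $c$ vertices in $P$ can exchange them for $N(P)$.

The *signature* of $P$ records, for each $i\le c$, the folios with boundary $N(P)$ obtainable by deleting $i$ vertices of $P$. It also records whether the degrees in $P$ are at most $\Delta$, and how many neighbors each vertex of $N(P)$ has in $P$, capped at $\Delta+1$. There are finitely many signatures, and they can be computed in polynomial time. Replace $P$ by a smallest piece with the same signature. ∎

To apply this lemma exhaustively, try all possible neighborhoods of size at most $c$.

**Lemma 8.2.** *There are constants $\Delta$ and $t_0$ such that for every $c'$ there is $q$ with the following property. In polynomial time, and with probability $2^{-O(k)}$, we can reduce to an instance in which:*

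1. *$|X|=O(k)$, and some solution avoids $X$;*
2. *$G-X$ is the disjoint union of a $K_{t_0}$-minor-free graph and a graph $\Gamma$ whose vertices have degree at most $\Delta$ in $G$;*
3. *every $P\subseteq V(\Gamma)$ with $|N(P)|\le c'$ has at most $q$ vertices.*

*Proof.* Guess an inclusion-maximal intersection of a solution with $X$, delete it, and decrease the budget. Now every solution avoids $X$, and Lemma 8.1 preserves this property. Let $c$ come from Proposition 3.4(c). Apply Lemma 8.1 exhaustively with neighborhood bound $2\alpha+2c+1$, and let $q_1$ be the resulting size bound.

Decompose $G-X$ by Proposition 3.4(c), and apply Lemma 3.3 with $L=2\alpha$. This marks $O(k)$ nodes. Call the components outside $X$ and the marked bags *appendages*. Each appendage has at most $q_1$ vertices.

Let $X_1$ contain the adhesion set of every tree edge that is incident with a marked node and lies on a path between marked nodes. For each marked torso of the bounded-degree kind, also put its at most $c$ vertices of high degree into $X_1$. Then $|X_1|=O(k)$, and each component of $G-X-X_1$ meets at most one marked bag. The components that meet no bag of the bounded-degree kind are $K_{t_0}$-minor-free, where $t_0=q_1+c+1$.

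Consider a vertex $v\notin X_1$ in a marked bag of the bounded-degree kind. Let $P_v$ consist of $v$ and the appendages adjacent to it. Each $P_v$ is connected and meets at most $c$ other such sets. By Corollary 3.2, only $O(k)$ of them have $2\alpha$ or more neighbors in $X$. Add those vertices $v$ to $X_1$.

For every other $v$, the union of its adjacent appendages has at most $2\alpha+c+1$ neighbors, and so at most $q_1$ vertices. Therefore all vertices in the remaining components have degree at most $\Delta=q_1+2\alpha+2c$. These components form $\Gamma$.

Add $X_1$ to $X$ and guess a maximal intersection again. Finally, apply Lemma 8.1 exhaustively inside $\Gamma$ with parameters $c'$ and $\Delta$. ∎

### 8.2 Rich sets

Distances are measured in $\Gamma$, and $\partial P$ is the neighborhood of $P$ in $\Gamma$. Put $\theta=10r^2$ and $c'=4\Delta\theta+2\alpha$. Take $q$ from Lemma 8.2, and put
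$$\ell=\theta(\Delta q+1)+1,\qquad \lambda=4r\ell,\qquad t=\Delta^{\ell}+4\theta+t_0.$$

A connected set $R\subseteq V(\Gamma)$ is *unbreakable* if deleting at most $\theta$ of its vertices always leaves at most one component with more than $q$ vertices. Then every separation of $\Gamma[R]$ of order at most $\theta$ has a side with fewer than $\ell$ vertices. An unbreakable set is *rich* if it contains a $K_t$ minor.

**Lemma 8.3.** *Let $R$ be rich and $B\subseteq V(G)$. Let $J$ be a subgraph of $G$ containing $\Gamma[R]-B$, and let $T\subseteq V(J)$ satisfy $|T|+|B\cap R|\le\theta$. Then $J$ has a separation $(P,P')$ with $T\subseteq P$ and $|P\cap R|<\ell$ such that any disjoint pairs in $P\cap P'$ can be joined by disjoint paths with interiors outside $P$.*

*Proof.* Consider the branch sets of the $K_t$ minor that avoid $B$. Choose $(P,P')$ of minimum order such that $T\subseteq P$ and one of these branch sets avoids $P$. The order is at most $|T|$.

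At least $t-\theta$ branch sets lie in $P'\setminus P$. Adding $B\cap R$ to the separator gives a separation of $\Gamma[R]$ of order at most $\theta$, so $|P\cap R|<\ell$. By minimality, Proposition 3.4(d) applies to $P\cap P'$ in $J[P']$. ∎

Fix a solution $S$ that avoids $X$, and a rich set $R$ disjoint from $S$. We use the following terms.

- $R^\circ$ is the set of vertices of $R$ at distance more than $\lambda$ from $\partial R$.
- A *tail* is a path of $\ell$ vertices in $\Gamma[R]$. Every vertex of $R$ starts one.
- $A$ is the set of vertices of $X$ with at least $\beta$ neighbors in $R^\circ$. The constant $\beta$ is so large that any $\beta$ vertices of $\Gamma$ include one at distance more than $2\lambda$ from any prescribed $2\theta\ell$ vertices.
- A vertex of $\Gamma$ is *hot* if it is adjacent to $X\setminus A$ or is a branch vertex of some model of $K_r$ in $G$.

By the choice of $\beta$, we can attach *fresh* tails to vertices of $A$. These start in $R^\circ$, far from each other and from prescribed vertices.

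**Lemma 8.4.** *We have $|A|<r$, and $R$ contains $O(|N(R)|)$ hot vertices.*

*Proof.* We use Lemma 8.3 in the following form.

$(*)$ Take $B\subseteq R$ and disjoint paths in $\Gamma[R]-B$. Some of the paths are tails, arranged in pairs, and the others are called links. Suppose $|B|$ plus the number of ends is at most $\theta$. Then $\Gamma[R]-B$ has disjoint paths joining the two ends of each link and the first vertices of each pair of tails.

To see this, let $T$ consist of the vertices to be joined. No tail fits inside $P$. Follow each path from its ends in $T$ until it first meets $P\cap P'$. Keep a link if it is thereby complete, and make all other connections outside $P$.

If $|A|\ge r$, attach $r-1$ fresh tails to each of $r$ vertices of $A$. Then $(*)$ gives a model of $K_r$ in $G-S$, a contradiction.

Call $v\in R^\circ$ *clean* if no vertex within distance $\lambda$ of it is adjacent to $X\setminus A$. All but $O(|N(R)|)$ vertices of $R$ are clean. Let a clean vertex $v$ be a branch vertex of a model $M$ in $G$.

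Call a subdivided edge of $M$ *short* if it lies in $\Gamma$ and has at most $2\ell$ internal vertices. Let $B$ be the set of branch vertices reachable from $v$ along short edges. Follow any other subdivided edge from an end in $B$. Either it reaches $A$ within $\ell$ steps, or its next $\ell$ vertices form a tail. Call this initial part a *stub*. The tails so obtained are disjoint, and all these short edges and stubs stay within distance $\lambda$ of $v$, apart from their ends in $A$.

Suppose all branch vertices lie in $B\cup A$. Regard an end in $A$ as a trivial stub. Keep the short edges, and keep each subdivided edge whose two stubs reach the same vertex of $A$. For every other subdivided edge, extend each stub ending in $A$ by a fresh tail, and pair the two tails. Then $(*)$ gives a model in $G[R\cup A]$, a contradiction.

So some branch vertex $w$ lies outside $B\cup A$. The model contains $r-1$ internally disjoint paths from $v$ to $w$, and each of them traverses a stub. Hence $v$ has a *fan*: $r-1$ paths, disjoint apart from $v$, each of which is a tail attached to $v$ or ends at its own vertex of $A$.

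If more than a constant number of clean vertices have such fans, then $r$ of them are pairwise more than $2\lambda$ apart and use the same set $A'\subseteq A$. Take $A'$ and $r-|A'|$ of these vertices as branch vertices. Each chosen vertex has paths to all of $A'$ and exactly $r-1-|A'|$ tails for the other chosen vertices. Add fresh tails for the pairs within $A'$. Again $(*)$ gives a model in $G-S$, a contradiction. ∎

### 8.3 Pushing a solution to a minimum cut

**Lemma 8.5.** *Let $R^\circ\subseteq C\subseteq V(\Gamma)$. Suppose that no set between $R^\circ$ and $C$ has a smaller boundary than $C$, and that no vertex of $C\setminus R$ is within distance $\lambda$ of a hot vertex. Then some solution is contained in $(S\setminus C)\cup\partial C$.*

*Proof.* By Menger's theorem there are disjoint paths $\pi_z$, one for each $z\in\partial C$, running from $z$ to $\partial R^\circ$ with all other vertices in $C$. Put
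$$S'=(S\setminus C)\cup\{z\in\partial C:\pi_z\text{ meets }S\}.$$
Each new vertex is charged to a different vertex of $S\cap C$, so $|S'|\le|S|$.

Suppose $G-S'$ contains a model $M$. We construct a model in $G-S$. Write $O=C\setminus R$, so that $S\cap C\subseteq O$. Let $B$ be the set of branch vertices of $M$ outside $A$. No vertex within distance $2\ell+1$ of $O$ lies in $B$ or is adjacent to $B$ or to $X\setminus A$.

The graph $M-B-A$ is a linkage. Each end of each of its paths attaches to $B$ or to $A$. Let $T_0$ be the set of ends attaching to $B$. Both $B$ and $T_0$ avoid $S$.

For each end attaching to a vertex $x\in A$, choose a fresh tail at $x$. Choose these tails to avoid $B$, and to avoid the first $\ell$ vertices of $R$ met along the linkage from each end in $T_0$. Apply Lemma 8.3 to $J=G-S-A-B$. As $T$, take $T_0$ and the first vertices of the fresh tails. Each fresh tail meets $P\cap P'$, and we truncate it at the first such vertex.

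Let $K$ be the set of vertices reachable from $O$, including $O$ itself, by paths in $\Gamma$ whose later vertices lie in $P$ and whose edges each have an end in $C$. Since $C\setminus O\subseteq R$ and $|P\cap R|<\ell$, every vertex of $K$ is within distance $2\ell$ of $O$. Thus $K$ avoids $T_0$ and the fresh tails.

From each end in $T_0$, follow its path until the path ends, meets $P\cap P'$, or meets $K$. Suppose we are at $u\in P\setminus(P'\cup K)$, and let $u'$ be the next vertex. If $u'\in K\cap C$, then $u\notin X$, and so $u\in K$, a contradiction. In particular $u'\notin S\cap C$. Hence $u'$ lies in $J$, and therefore in $P$. So the walk stays in $J[P]$, and it can enter $K$ only at a vertex $z\in\partial C$.

In that case $z\notin S'$, so $\pi_z$ avoids $S$. Continue along $\pi_z$. Until it meets $P\cap P'$, it stays in $J[P]$ and in $K$. Its last vertex is at distance at least $\lambda$ from $O$, so it does meet $P\cap P'$. Stop there.

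Keep a path of the linkage unchanged if it was traversed completely before any such continuation, or if the walks from its two ends stopped at the same vertex. For every other path, both ends now have routes to $P\cap P'$. An end attaching to $A$ uses its fresh tail.

These routes and the kept paths are disjoint. The continuations lie in $K$ and on distinct paths $\pi_z$. The parts taken from $M$ meet $K$ only at the corresponding vertices $z$. They also have fewer than $\ell$ vertices in $R$, so they avoid the fresh tails.

Join the appropriate pairs outside $P$ by Lemma 8.3. This gives a model of $K_r$ in $G-S$, a contradiction. ∎

We next show that a suitable $C$ can be guessed. Let $\Omega\subseteq V(\Gamma)\setminus R$ be a given set to be avoided, and put $j=|N(R)|$.

**Lemma 8.6.** *There is a set $C$ that avoids $\Omega$, satisfies the hypotheses of Lemma 8.5, and has $|\partial C|+|R\setminus C|=O(j)$. Given only the instance, $\Omega$ and one vertex $y\in R$, we can guess both $C$ and $R\setminus C$ with probability $2^{-O(j)}$, in time $2^{O(j)}n^{O(1)}$.*

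*Proof.* Guess $j$, choosing the value $i$ with probability $2^{-i}$. With $X$ as the targets, $R$ is contained in an important set of $G$ with at most $j$ neighbors. These neighbors include $A$. Guess this set by Proposition 3.4(e), and then guess $A$. The hot vertices can now be computed using [3].

From now on the targets are $\Omega$ and the vertices within distance $\lambda$ of a hot vertex. By Lemma 8.4, $R$ contains $O(j)$ targets.

Consider the sets that contain $R^\circ$, contain no target outside $R$, and have each component meeting $R^\circ$. Among those with the smallest boundary, let $C$ be maximal. It satisfies the hypotheses of Lemma 8.5. Also $|\partial C|\le|\partial R^\circ|=O(j)$ and $|R\setminus C|\le|R\setminus R^\circ|=O(j)$.

Delete the targets from $C$ and let $D$ be a remaining component. We claim that $D$ is important in $\Gamma$. Let $D'\supseteq D$ be any connected target-free set with the smallest possible boundary. Then $|\partial(C\cap D')|\ge|\partial D'|$, so submodularity gives $|\partial(C\cup D')|\le|\partial C|$. By maximality $D'\subseteq C$, and thus $D'=D$. This proves the claim.

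The boundaries of these components lie in $\partial C$ or among the targets in $R$. Since degrees are bounded, their total size is $O(j)$.

Explore the connected set $C\cup R$ from $y$. For each examined vertex, guess whether it is a target in $C$, a non-target in $C$, a vertex of $R\setminus C$, or outside $C\cup R$. In the second case, guess the boundary size $b$ of its component with probability $2^{-b-1}$, and guess the component among at most $4^b$ important sets. Then examine the neighbors of whatever was found. In total $O(j)$ vertices are examined and $O(j)$ bits are guessed. ∎

### 8.4 The algorithm

The algorithm maintains a set $U\subseteq V(\Gamma)$ of processed vertices and a set $\Phi\supseteq\partial U$ of frozen vertices. Both are initially empty. Put $\Gamma'=\Gamma-U-\Phi$.

For the analysis we maintain a solution $S$ avoiding $X\cup U$, and a set $Z\supseteq S\cap V(\Gamma')$. Initially $Z=S\cap V(\Gamma)$. The components of $\Gamma'-Z$ are the *pieces*. Whenever a piece is not unbreakable, we *split* it by adding the offending set of at most $\theta$ vertices to $Z$.

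To *process* a rich piece $R$, take $C$ from Lemma 8.6 with $\Omega=U\cup\Phi$. Add $C$ to $U$ and $(R\cup\partial C)\setminus C$ to $\Phi$. Update $S$ by Lemma 8.5. The invariants are preserved, and pieces only shrink or disappear.

**Lemma 8.7.** *In any such process, $|Z|=O(k)$. The sum of $|N(R)|$ over the processed pieces is also $O(k)$.*

*Proof.* Let $Z^*$ be the set of all vertices ever placed in $Z$. After $s$ splits, $|Z^*|\le k+\theta s$.

Let $\Phi^*$ contain each frozen vertex that, when it was first frozen, lay outside $Z$ and outside the processed piece $R$. Such a vertex $z$ lies in another piece. So its path $\pi_z$ from Lemma 8.5 contains a vertex of $Z\cap C$. These paths are disjoint, and a vertex enters $U$ only once. Hence $|\Phi^*|\le|Z^*|$.

A vertex frozen inside $R$ is adjacent to no other piece. Thus every piece has its boundary in $Z^*\cup\Phi^*$. Every piece also avoids the initial solution. By Lemma 3.1(a), any $p$ disjoint pieces, possibly from different times, satisfy
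$$\sum|N(R)|\le2\Delta(k+\theta s)+\alpha(|X|+p).\tag{1}$$

Each split creates two disjoint pieces with more than $q$ vertices. Since pieces form a laminar family, $s$ splits yield $s$ disjoint pieces of this size. Each has more than $c'$ neighbors by Lemma 8.2. With $p=s$, inequality (1) and the choice of $c'$ give $s=O(k)$.

The processed pieces are also disjoint and have more than $c'\ge2\alpha$ neighbors each. So (1) bounds their sum by $O(k)$. ∎

It remains to find a vertex in a rich piece. Choose a constant integer $\gamma$ such that $\gamma k\ge2|Z|$ always holds.

Excluding $K_t$ as a minor is the same as excluding a finite family of topological minors with a subcubic member. So the second case of Theorem 1 finds minimum sets of size at most $\gamma k$ that hit all $K_t$ minors. We amplify its success probability. Add the vertices of $\Gamma'$ one at a time, computing a minimum hitting set $H$ each time. Stop when $|H|=\gamma k$ or the vertices run out.

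Suppose $|H|=\gamma k$. Every $K_t$ minor that avoids $Z$ lies in a rich piece. Thus $Z$, together with the vertices of $H$ in rich pieces, is also a hitting set for the current subgraph. By minimality, at least half of $H$ lies in rich pieces. Choose $y\in H$ at random, process its piece using Lemma 8.6, and repeat.

By Lemma 8.7, a run in which all guesses are right has $O(k)$ rounds, ends with $|\Phi|=O(k)$, and occurs with probability $2^{-O(k)}$. We abandon runs that exceed these bounds or that guess a size exceeding the corresponding $O(k)$ bound.

When the vertices run out, $\Gamma'-H$ is $K_t$-minor-free. Output $G$ with $X\cup\Phi\cup H$ in place of $X$, and with $D=U$. This is an instance as in Theorem 3, and the maintained solution avoids $D$. Its solutions lift through the replacements of Lemma 8.1. This proves Theorem 4. ∎

## 9 A Double-Exponential Lower Bound: Proof of Theorem 2

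We reduce from Multicolored Clique with $k$ color classes and $n$ vertices, which is W[1]-hard.

**Options and labels.** Create $p=k+\binom k2$ groups of *options*. There is one group for the vertices of each color class, and one for the edges between each pair of classes. Name the vertices by strings of $\lceil\log n\rceil$ bits.

A vertex $v$ of class $i$ receives the labels $(i,j,b,v_b)$ for all $j\ne i$ and all bit positions $b$. For an edge between classes $i$ and $j$ whose end in class $i$ is $u$, we assign the labels $(i,j,b,1-u_b)$ for all $b$, and symmetrically for its other end.

A multicolored clique exists exactly when we can choose one option from each group with pairwise disjoint label sets. The number of labels is $m=O(k^2\log n)$. We may assume that $m$ is large.

**Gadgets.** We need $m+2$ pairwise non-isomorphic 2-connected graphs with the same numbers of vertices and edges, each having a vertex of degree at least five. Among $s$-vertex graphs containing a spanning wheel, there are $2^{\Omega(s^2)}$ such graphs. Among triangulated $s$-gons there are $2^{\Omega(s)}$. So we can take $s=O(\sqrt{\log m})$, or $s=O(\log m)$ with outerplanar gadgets. In both cases the gadgets can be listed in polynomial time.

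Name them $L$, $R$, and $D_\sigma$ for the labels $\sigma$, and fix a root in each. To *attach* a gadget to a vertex is to identify that vertex with the root of a new copy.

**The graph.** For a group with $g$ options, build a *corridor* with columns $0,\dots,g+1$ of two vertices each. Join consecutive columns completely, and add an edge inside each of the two end columns.

Attach $L$ to both vertices of column $0$ and $R$ to both vertices of column $g+1$. For $1\le i\le g$, attach $D_\sigma$ to both vertices of column $i$ for every label $\sigma$ of option $i$. Finally add a vertex $z$ adjacent to column $0$ of every corridor. The budget is $p$.

**The forbidden graphs.** The graph $H_0$ is a triangle with $L$ attached at one vertex and $R$ at another.

For a label $\sigma$, let $B_\sigma$ consist of two triangles sharing a center. Attach $D_\sigma$ at the center, $L$ at another vertex of the first triangle, and $R$ at another vertex of the second. Let $H_\sigma$ consist of two copies of $B_\sigma$ and a new vertex adjacent to the roots of both copies of $L$.

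The family $\mathcal F$ consists of $H_0$ and all $H_\sigma$. Its members are connected, and $h=O(s)$.

**Correctness.** A model of a gadget lies in one block. The block formed by a corridor and $z$ has maximum degree four. So such a model is exactly an attached copy of the same gadget. In a model of a forbidden graph, each attachment vertex therefore maps to an attachment vertex for that gadget.

Each corridor with its gadgets contains $H_0$. A solution must therefore delete exactly one vertex from each corridor with its gadgets. That vertex must lie in a column $i$ with $1\le i\le g$, since any other choice leaves a model of $H_0$. Conversely, such a deletion makes the other vertex $u$ of column $i$ a cut vertex between the two ends, and so destroys $H_0$. We say that it chooses option $i$.

A model of $B_\sigma$ now needs two cycles with a common center, one through a left end and one through a right end. The center must be one of the surviving cut vertices $u$. Each such $u$ does have these two cycles. So $H_\sigma$ is present exactly when two chosen options share the label $\sigma$. The reduction is correct.

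**Running time.** For a small enough constant $c$ we have $2^{ch^2}\le\sqrt m$, and $2^{\sqrt m}\le2^{O(k^2)}n$. An algorithm as in Theorem 2 would therefore put Multicolored Clique in FPT.

With outerplanar gadgets the same calculation applies to $2^{ch}$. Each corridor with $z$ has treewidth at most three. It is also planar: place the columns on concentric circles, alternately on the horizontal and the vertical axis, and put $z$ in an innermost face. Hence the whole graph is planar and has treewidth at most three. ∎

## 10 Conclusion and Future Directions

We have shown that subdivisions of any fixed clique can be hit in single-exponential time, and that general families require a double-exponential dependence on their size unless FPT = W[1].

It remains open whether *every* fixed finite family admits a $2^{O(k)}n^{O(1)}$ algorithm. Theorem 3 already holds for all families, so the obstacle lies in Section 8. For a general pattern, a rich piece may contain many potential branch vertices. After a cut is moved, an undeleted vertex on it may serve as a branch vertex with two paths to each side. The position of the cut then matters. Section 9 uses exactly this effect, but needs the patterns to grow with the input.

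We also ask for a deterministic version of Theorem 1, and for an algorithm whose dependence on $h$ matches Theorem 2.

## References

[1] F. V. Fomin, D. Lokshtanov, F. Panolan, S. Saurabh, M. Zehavi. Hitting topological minors is FPT. STOC 2020; arXiv:1904.02944.

[2] D. Tsur. Subexponential parameterized algorithms for graph modification problems. arXiv:2612.04656.

[3] M. Grohe, K. Kawarabayashi, D. Marx, P. Wollan. Finding topological subgraphs is fixed-parameter tractable. STOC 2011.

[4] P. A. Golovach, G. Stamoulis, D. M. Thilikos. Hitting topological minor models in planar graphs is fixed parameter tractable. SODA 2020.

[5] F. V. Fomin, D. Lokshtanov, N. Misra, S. Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012.

[6] E. J. Kim, A. Langer, C. Paul, F. Reidl, P. Rossmanith, I. Sau, S. Sikdar. Linear kernels and single-exponential algorithms via protrusion decompositions. ACM Trans. Algorithms, 2016.

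[7] B. M. P. Jansen, D. Lokshtanov, S. Saurabh. A near-optimal planarization algorithm. SODA 2014.

[8] I. Sau, G. Stamoulis, D. M. Thilikos. $k$-apices of minor-closed graph classes. II. Parameterized algorithms. arXiv:2004.12692.

[9] L. Morelle, I. Sau, G. Stamoulis, D. M. Thilikos. Faster parameterized algorithms for modification problems to minor-closed classes. ICALP 2023.

[10] M. Gorsky, M. T. Seweryn, S. Wiederrecht. The price of homogeneity is polynomial. arXiv:2602.01882.

[11] D. Cavallaro, M. Gorsky, S. Kreutzer, D. M. Thilikos, S. Wiederrecht. Optimal bounds for the $k$-disjoint paths problem. arXiv:2605.14902.

[12] J. Lee, R. Sharma, S. Wiederrecht. Hitting minors: stronger lower bounds. arXiv:2610.17664.

[13] H. L. Bodlaender, F. V. Fomin, D. Lokshtanov, E. Penninkx, S. Saurabh, D. M. Thilikos. (Meta) kernelization. J. ACM, 2016.

[14] J. Baste, I. Sau, D. M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. SIAM J. Comput., 2023.

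[15] D. Marx. Parameterized graph separation problems. Theoret. Comput. Sci., 2006.

[16] J. Chen, Y. Liu, S. Lu. An improved parameterized algorithm for the minimum node multiway cut problem. Algorithmica, 2009.

[17] F. Dorn, F. V. Fomin, D. M. Thilikos. Catalan structures and dynamic programming in $H$-minor-free graphs. J. Comput. System Sci., 2012.

[18] R. Thomas, P. Wollan. An improved linear edge bound for graph linkages. European J. Combin., 2005.

[19] J. van den Heuvel, P. Ossona de Mendez, D. Quiroz, R. Rabinovich, S. Siebertz. On the generalised colouring numbers of graphs that exclude a fixed minor. arXiv:1602.09052.

[20] O. Amini, F. V. Fomin, S. Saurabh. Counting subgraphs via homomorphisms. SIAM J. Discrete Math., 2012.

[21] M. Grohe, D. Marx. Structure theorem and isomorphism test for graphs with excluded topological subgraphs. SIAM J. Comput., 2015.

[22] N. Robertson, P. D. Seymour. Graph minors. XIII. The disjoint paths problem. J. Combin. Theory Ser. B, 1995.

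[23] K. Kawarabayashi, R. Thomas, P. Wollan. A new proof of the flat wall theorem. J. Combin. Theory Ser. B, 2018.

[24] I. Sau, G. Stamoulis, D. M. Thilikos. A more accurate view of the Flat Wall Theorem. arXiv:2102.06463.

[25] K. Kawarabayashi, Y. Kobayashi. Linear min-max relation between the treewidth of an $H$-minor-free graph and its largest grid minor. J. Combin. Theory Ser. B, 2020.

[26] N. Robertson, P. D. Seymour. Graph minors. XXII. Irrelevant vertices in linkage problems. J. Combin. Theory Ser. B, 2012.

[27] P. A. Golovach, G. Stamoulis, D. M. Thilikos. Combing a linkage in an annulus. SIAM J. Discrete Math., 2023.

[28] L. Babai, E. M. Luks. Canonical labeling of graphs. STOC 1983.
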